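\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Failure of Lipschitz approximability]{On the failure of Lipschitz approximability in subspaces of $\ell_p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Lipschitz retractions, approximation properties, type and cotype}
\subjclass[2020]{46B20, 46B28, 46B80, 54C15}

\begin{abstract}
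For every $1\le p<\infty$, $p\ne2$, we construct a subspace $X$ of $\ell_p$ whose identity is not a pointwise limit of equi-Lipschitz maps with relatively compact range. Hence no generating compact convex subset of $X$ is a Lipschitz retract of $X$, whatever the constant, and the problem of Godefroy and Ozawa has a negative answer even among uniformly convex spaces. Such a subspace exists in every Banach space that fails type $2-\ep$ or cotype $2+\ep$ for some $\ep>0$. In the opposite direction, we construct a uniformly convex space which has such a retract and fails the approximation property.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}
Godefroy and Ozawa asked in \cite{GO14} whether every separable Banach space admits a Lipschitz retraction onto a compact convex set with dense linear span. H\'ajek and Medina \cite{HM21} found such retractions in all spaces with a finite dimensional decomposition. Medina \cite{Med23} showed that $\alpha$-H\"older retractions exist in every separable space, for each $\alpha<1$. On the negative side, he constructed in \cite{Med} a space admitting no such retraction with constant $\lambda$, for one particular $\lambda>1$. That space is isomorphic to $\ell_1$, so it does admit one with a larger constant.

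A space with such a retraction is \emph{Lipschitz approximable}: its identity is the pointwise limit of an equi-Lipschitz sequence of maps with relatively compact range. If the maps are only required to be equi-uniformly continuous, one obtains Kalton's notion of an \emph{approximable} space \cite{Kal12}. A recent preprint of OpenAI \cite{OAI26} constructs a countable uniformly discrete metric space whose Lipschitz-free space fails the bounded approximation property, and deduces that this free space is not approximable. This already answers the question of Godefroy and Ozawa for general separable spaces. That example has the Schur property \cite{Kal04}, and its obstruction cannot occur in a reflexive space, since Kalton proved in \cite{Kal12} that every space with separable dual is approximable. To our knowledge, it has remained open whether every separable reflexive space, or even every subspace of $\ell_p$, is Lipschitz approximable or admits a retraction as above.

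We answer both questions negatively. Theorem \ref{main} gives, for each $1\le p<\infty$ with $p\neq2$, a subspace of $\ell_p$ which is not Lipschitz approximable. Thus the conclusion of \cite{Med} holds for all $\lambda$ at once, in a single uniformly convex space. The same theorem finds such a subspace in every Banach space that fails type $2-\ep$ or cotype $2+\ep$ for some $\ep>0$. By Kalton's theorem our reflexive examples are approximable, so the two notions of approximability are different. The proof does not use \cite{OAI26}.

The linear part of the argument is classical in spirit. The comparison of consecutive traces is due to Enflo \cite{Enf73}, and our space is a tensor product version of the construction of Szankowski \cite{Sza78} (see also \cite[Section 1.g]{LT79}). Averages of derivatives were used in \cite{GK03,HM21,HM22} to linearise maps whose range is finite dimensional, or very close to being so. For a map whose range is merely compact, derivatives need not be compact operators. The new point is that they do not have to be: if the average is taken along two Gaussian vectors of different sizes, compactness of the range makes one trace small, and this suffices.

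Finally, one may wonder whether any space without the approximation property would do. Indeed, H\'ajek and Medina \cite{HM22} showed that a Lipschitz retraction onto a sufficiently flat generating convex set forces the bounded approximation property. On the other hand, Godefroy \cite{God20} observed that some Lipschitz approximable spaces fail the approximation property. Theorem \ref{second} shows that even the existence of a Lipschitz retraction onto a generating compact convex set does not imply the approximation property. So the flatness assumption of \cite{HM22} cannot be removed.

Section \ref{mainsec} starts with an outline and continues with the construction and the proof of Theorem \ref{main}. Section \ref{secondsec}, which can be read independently, contains Theorem \ref{second}.

\subsection{Definitions and notation}
All Banach spaces are real, subspaces are closed, and $B_X$ is the closed unit ball of $X$. We write $\N=\{1,2,\dots\}$ and $\N_0=\N\cup\{0\}$, and $p'$ is the exponent conjugate to $p$.

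A map $f$ is $\lambda$-\emph{Lipschitz} if $\|f(x)-f(y)\|\le\lambda\|x-y\|$ for all $x,y$. A \emph{retraction} of $X$ onto $K\subset X$ is a map $R:X\to K$ which fixes each point of $K$. The set $K$ is \emph{generating} if $\overline{\spn}(K)=X$.

For a random vector $G$ in a Banach space we put $\|G\|_{L_2}=(\E\|G\|^2)^{1/2}$. We use the Gaussian integration by parts formula: if $g$ is a standard Gaussian vector in a Euclidean space $H$ and $\psi:H\to H$ is Lipschitz and of class $C^1$, then
\begin{equation}\label{ibp}
\E\langle g,\psi(g)\rangle=\E\tr D\psi(g).
\end{equation}
For type, cotype, finite representability and the approximation property we refer to \cite{LT77,LT79}.

\section{Main result}\label{mainsec}

\subsection{Sketch of the proof}
The space $X$ is spanned by finite dimensional blocks. Each operator $T$ has a normalised trace $\beta_n(T)$ on the $n$-th block, and
$$|\beta_m(T)-\beta_n(T)|\le\ep_m\|T\|\qquad(m<n),$$
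where $\ep_m\to0$. We need one further feature. The traces can be written as $\beta_n(T)=\E\,G_n^*(TG_n)$, where $G_n\in X$ and $G_n^*\in X^*$ are jointly Gaussian and have second moments bounded independently of $n$. These properties are collected in Proposition \ref{props}.

Fix $\lambda$, then a large $m$ and a small $\delta>0$. Suppose that $f$ is $\lambda$-Lipschitz, has relatively compact range and almost fixes the typical values of $G_m$. For $n>m$ consider
$$\Gamma=G_m+\delta G_n,\qquad T=\E\,Df(\Gamma).$$
Integrating by parts in the first summand gives $\beta_m(T)=\E\,G_m^*(f(\Gamma))$, which is close to $1$ uniformly in $n$. Integrating by parts in the second gives $\beta_n(T)=\delta^{-1}\E\,G_n^*(f(\Gamma))$. This tends to $0$ as $n\to\infty$, because $G_n^*$ vanishes on the earlier blocks and these blocks almost contain the range of $f$. Since $\|T\|\le\lambda$, we reach a contradiction. Lemma \ref{key} performs the integration by parts, and Theorem \ref{precise} is the resulting quantitative statement.

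\subsection{Final construction}
Our goal is the following result.

\begin{theorem}\label{main}
Let $Z$ be a Banach space which fails type $r$ for some $r<2$, or fails cotype $q$ for some $q>2$. For instance, $Z$ may be $c_0$, or $\ell_p$ with $1\le p<\infty$ and $p\ne2$. Then $Z$ has a separable subspace $X$ which is not Lipschitz approximable. In particular, for every $\lambda\geq 1$, there is no $\lambda$-Lipschitz retraction from $X$ onto a generating compact convex subset of $X$.
\end{theorem}

Fix exponents $(p_n)_{n\in\N}$ with $1<\inf p_n\le\sup p_n<\infty$, either all smaller than $2$ or all greater than $2$. We require that the numbers $\gamma_n=\frac n9\big(\frac1{p_n}-\frac12\big)$ satisfy
\begin{equation}\label{adm}
|\gamma_{n+1}-\gamma_n|\le1\quad(n\in\N),\qquad\sum_{n}2^{-|\gamma_n|}<\infty.
\end{equation}
Every constant sequence $p_n=p\in(1,\infty)\setminus\{2\}$ qualifies, and only this case is needed for Theorem \ref{main}.

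Let $H_n=(\R^2)^{\otimes n}$ be the Euclidean space of real functions on $\{0,1\}^n$. For $S\subset\{1,\dots,n\}$ and $1<p<\infty$, put
$$\|h\|_{S,p}=\bigg(\sum_{\eta\in\{0,1\}^S}\Big(\sum_{\xi\in\{0,1\}^n,\ \xi|_S=\eta}h(\xi)^2\Big)^{p/2}\bigg)^{1/p}\qquad(h\in H_n).$$
This is the norm of an $\ell_p$-sum of $2^{|S|}$ Euclidean spaces, and its dual norm is $\|\cdot\|_{S,p'}$.

\begin{fact}\label{mixed}
If $w_1,\dots,w_n\in\R^2$, then
\begin{equation}\label{product}
\|w_1\otimes\dots\otimes w_n\|_{S,p}=\prod_{i\in S}\|w_i\|_p\prod_{i\notin S}\|w_i\|_2 .
\end{equation}
If $g$ is a standard Gaussian vector in $H_n$, then
\begin{equation}\label{gauss}
\big(\E\|g\|_{S,p}^2\big)^{1/2}\le\kappa_p\,2^{n/2}\,2^{|S|(1/p-1/2)},
\end{equation}
where $\kappa_p$ is the $L_{\max\{p,2\}}$-norm of a standard normal variable.
\end{fact}
\begin{proof}
For an elementary tensor both sums factor, which gives \eqref{product}. If $p\le2$, then \eqref{gauss} follows from H\"older's inequality $\|g\|_{S,p}\le2^{|S|(1/p-1/2)}\|g\|_2$. If $p>2$, then $\E\|g\|_{S,p}^p=2^{|S|}\E\|\tilde g\|_2^p$, where $\tilde g$ is standard Gaussian in dimension $d=2^{n-|S|}$. The triangle inequality in $L_{p/2}$ gives $(\E\|\tilde g\|_2^p)^{2/p}\le d\kappa_p^2$, and \eqref{gauss} follows.
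\end{proof}

For $n\in\N$ and $a\in\{1,2,3\}$ we set
$$S_{n,a}=\{1\le i\le n-1:\ i\equiv3n+a \ (\mathrm{mod}\ 9)\},\qquad\sigma_{n,a}=|S_{n,a}|\Big(\frac1{p_n}-\frac12\Big).$$
For each $n\ge2$, the nine sets $S_{m,b}$ with $|m-n|\le1$ are pairwise disjoint subsets of $\{1,\dots,n\}$. Since $|S_{m,b}|$ differs from $m/9$ by at most $1$, condition \eqref{adm} gives
\begin{equation}\label{sigma}
|\sigma_{m,b}-\gamma_n|\le2\qquad\text{whenever }|m-n|\le1.
\end{equation}
We write $\|\cdot\|_{n,a}$ for the norm $\|\cdot\|_{S_{n,a},p_n}$ on $H_n$, and $\|\cdot\|_{n,a}^*$ for its dual. Let $F_n$ be the space $H_n\times H_n\times H_n$ with the norm $\|(h_1,h_2,h_3)\|=\max_a\|h_a\|_{n,a}$.

We work in any Banach space $W$ equipped with operators $J_n:F_n\to W$ and $P_n:W\to F_n$ such that
\begin{equation}\label{ambient}
\sup_n\big(\|J_n\|+\|P_n\|\big)<\infty,\qquad P_nJ_n=\Id,\qquad P_nJ_m=0\quad(m\ne n).
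\end{equation}
The $\ell_2$-sum of the spaces $F_n$ is an example. The three components of $P_n$ are denoted by $P_{n,a}:W\to H_n$.

Choose unit vectors $u_1,u_2,u_3\in\R^2$ at mutual angles $2\pi/3$. They satisfy
\begin{equation}\label{frame}
\sum_{a=1}^3u_a=0,\qquad\sum_{a=1}^3\langle v,u_a\rangle u_a=\frac32v\quad(v\in\R^2).
\end{equation}
Let $I_a:H_n\to H_{n+1}$ be the isometry $I_ah=h\otimes u_a$. Its adjoint is given by $I_a^*(h\otimes v)=\langle v,u_a\rangle h$. For $n\ge2$ define $A_n:H_n\to W$ by
$$A_nh=J_{n-1}(I_1^*h,I_2^*h,I_3^*h)+J_n(h,h,h).$$
Our space is
$$X=\overline{\bigcup_{n\ge2}X_n},\qquad\text{where }X_n=A_2(H_2)+\dots+A_n(H_n).$$
For $n\ge2$ we also define $B_n:X\to H_n$ by $B_nx=\frac13\sum_{a=1}^3P_{n,a}x$.

\begin{fact}\label{coord}
For $m,n\ge2$ we have $B_nA_n=\Id$, and $B_nA_m=0$ if $m\ne n$. Moreover,
\begin{equation}\label{other}
B_{n+1}x=\frac23\sum_{a=1}^3I_aP_{n,a}x\qquad(x\in X).
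\end{equation}
\end{fact}
\begin{proof}
The operator $P_{n,a}A_m$ equals $\Id$ if $m=n$, equals $I_a^*$ if $m=n+1$, and vanishes otherwise. By \eqref{frame}, $\sum_aI_a=0$ and $\sum_aI_aI_a^*=\frac32\Id$. This proves the first assertion. It also shows that both sides of \eqref{other} agree on each $A_m(H_m)$, and hence on $X$.
\end{proof}

Let $g_n\in H_n$, $n\geq2$, be independent standard Gaussian vectors. We define random vectors in $X$ and $X^*$, respectively, by
$$G_n=2^{-n/2-\gamma_n}A_ng_n,\qquad G_n^*=2^{-n/2+\gamma_n}B_n^*g_n.$$
For a linear operator $T:X_N\to X$ and $2\le n\le N$, let
$$\beta_n(T)=2^{-n}\tr(B_nTA_n).$$

\begin{proposition}\label{props}
There is $C\ge1$ such that the following hold for every $n\ge2$.
\begin{enumerate}
\item $\E\,G_n^*(G_n)=1$, and $G_{n+1}^*$ vanishes on $X_n$.
\item $\|G_n\|_{L_2}\le C$ and $\|G_n^*\|_{L_2}\le C$.
\item If $N>n$ and $T:X_N\to X$ is linear, then
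$$|\beta_{n+1}(T)-\beta_n(T)|\le C\,2^{-|\gamma_n|}\|T\|.$$
\end{enumerate}
\end{proposition}
\begin{proof}
Let $L$ be the supremum in \eqref{ambient}.

(1): By Fact \ref{coord}, $G_n^*(G_n)=2^{-n}\|g_n\|_2^2$ and $B_{n+1}$ vanishes on $X_n$.

(2): We have
\begin{align*}
\|A_ng_n\|&\le L\sum_a\big(\|I_a^*g_n\|_{n-1,a}+\|g_n\|_{n,a}\big),\\
\|B_n^*g_n\|&\le L\sum_a\|g_n\|_{n,a}^*.
\end{align*}
Since $I_a$ is an isometry, $I_a^*g_n$ is a standard Gaussian vector in $H_{n-1}$. By \eqref{gauss} and \eqref{sigma}, the $L_2$-norms of the right-hand sides are at most a constant times $2^{n/2+\gamma_n}$ and $2^{n/2-\gamma_n}$, respectively. The constant does not depend on $n$, because $(p_n)$ and $(p_n')$ are bounded.

(3): By \eqref{other} and the cyclicity of the trace,
$$\beta_{n+1}(T)=\frac{2^{-n}}3\sum_a\tr(P_{n,a}TA_{n+1}I_a).$$
Therefore
\begin{equation}\label{diff}
\beta_{n+1}(T)-\beta_n(T)=\frac13\sum_a2^{-n}\tr(P_{n,a}TD_a),\qquad D_a=A_{n+1}I_a-A_n.
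\end{equation}
Fix $a$. For $w\in H_n$ we have
$$D_aw=-J_{n-1}\big((I_b^*w)_{b=1}^3\big)+J_n\big(((\langle u_a,u_b\rangle-1)w)_{b=1}^3\big)+J_{n+1}(I_aw,I_aw,I_aw).$$
The coefficient $\langle u_a,u_b\rangle-1$ is $0$ for $b=a$ and $-3/2$ otherwise. Hence $\|D_aw\|\le4L\,\mu(w)$, where
$$\mu(w)=\max\Big\{\max_b\|I_b^*w\|_{n-1,b},\ \max_{b\ne a}\|w\|_{n,b},\ \max_b\|I_aw\|_{n+1,b}\Big\}.$$
All the sets $S_{m,b}$ involved in $\mu$ are contained in $\{1,\dots,n\}\setminus S_{n,a}$.

We compute the trace in an orthonormal basis of $H_n$ made of elementary tensors $w=w_1\otimes\dots\otimes w_n$. In each factor we use either the canonical basis of $\R^2$, whose vectors have $\ell_p$-norm $1$, or the rotated basis $2^{-1/2}(1,\pm1)$, whose vectors have $\ell_p$-norm $2^{1/p-1/2}$. Note that $I_b^*w=\langle w_n,u_b\rangle\, w_1\otimes\dots\otimes w_{n-1}$ with $|\langle w_n,u_b\rangle|\le1$. Thus \eqref{product} applies to every term of $\mu(w)$.

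\textbf{Case 1,} all the exponents are smaller than $2$. We use the rotated basis for $i\in S_{n,a}$ and the canonical one for the remaining $i$. By \eqref{product} and \eqref{sigma},
$$\|w\|_{n,a}^*=2^{-\sigma_{n,a}}\le4\cdot2^{-|\gamma_n|},\qquad\mu(w)\le1.$$

\textbf{Case 2,} all the exponents are greater than $2$. We use the canonical basis for $i\in S_{n,a}$ and the rotated one for the remaining $i$. Now $\gamma_n<0$, and
$$\|w\|_{n,a}^*=1,\qquad\mu(w)\le\max_{|m-n|\le1,\ b}2^{\sigma_{m,b}}\le4\cdot2^{-|\gamma_n|}.$$

In both cases, each of the $2^n$ basis vectors satisfies
$$|\langle w,P_{n,a}TD_aw\rangle|\le L\|T\|\,\|w\|_{n,a}^*\|D_aw\|\le16L^2\,2^{-|\gamma_n|}\|T\|.$$
Summing over the basis and using \eqref{diff} proves (3).
\end{proof}

Put $\ep_m=C\sum_{k\ge m}2^{-|\gamma_k|}$, so that $\ep_m\to0$. The next lemma carries the trace estimate over to nonlinear maps.

\begin{lemma}\label{key}
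Let $f:X\to X$ be $\lambda$-Lipschitz, let $2\le m<n$ and $\delta>0$, and put $\Gamma=G_m+\delta G_n$. Then
$$\Big|\E\,G_m^*\big(f(\Gamma)\big)-\frac1\delta\,\E\,G_n^*\big(f(\Gamma)\big)\Big|\le\lambda\ep_m.$$
\end{lemma}
\begin{proof}
Only the restriction of $f$ to the finite dimensional space $X_n$ is involved. By convolution with smooth compactly supported probability densities on $X_n$, this restriction is a uniform limit of $\lambda$-Lipschitz maps $X_n\to X$ of class $C^1$. Both expectations pass to uniform limits. So we may assume that $f:X_n\to X$ is of class $C^1$.

Define $T:X_n\to X$ by the Bochner integral $Tx=\E\,Df(\Gamma)x$. Then $\|T\|\le\lambda$. For a fixed value of $g_n$, apply \eqref{ibp} to the map
$$\psi(h)=B_mf\big(2^{-m/2-\gamma_m}A_mh+\delta G_n\big)\qquad(h\in H_m).$$
After averaging over $g_n$ we get
\begin{align*}
\E\,G_m^*\big(f(\Gamma)\big)&=2^{-m/2+\gamma_m}\,\E\langle g_m,B_mf(\Gamma)\rangle\\
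&=2^{-m}\,\E\tr\big(B_mDf(\Gamma)A_m\big)=\beta_m(T).
\end{align*}
If instead we fix $g_m$ and integrate by parts in $g_n$, the chain rule produces an extra factor $\delta$, so that $\E\,G_n^*(f(\Gamma))=\delta\beta_n(T)$. Finally, $|\beta_m(T)-\beta_n(T)|\le\lambda\ep_m$ by Proposition \ref{props}(3).
\end{proof}

We can now prove a quantitative form of the main result.

\begin{theorem}\label{precise}
There is $c>0$ with the following property. For every $\lambda\ge1$ there is a finite set $M_\lambda\subset X$ such that, if $f:X\to X$ is $\lambda$-Lipschitz and
$$\|f(x)-x\|\le c\qquad(x\in M_\lambda),$$
then $f(X)$ is not contained in $K+\frac c\lambda B_X$ for any compact set $K\subset X$.
\end{theorem}
\begin{proof}
Let $c=1/(30C^3)$. Given $\lambda\geq1$, put $\delta=1/(5C^2\lambda)$ and fix $m\ge2$ with $\lambda\ep_m\le1/5$. Take a finitely valued random vector $\widetilde G$ in $X$ with $\|G_m-\widetilde G\|_{L_2}\le c/(\lambda+1)$. Let $M_\lambda$ be its set of values.

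Suppose that $f$ is as in the statement and that $f(X)\subset K+\frac c\lambda B_X$ with $K$ compact. Choose $n>m$ such that every point of $K$ is within distance $c/\lambda$ of $X_{n-1}$, and put $\Gamma=G_m+\delta G_n$. Every value of $f$ is then within $2c/\lambda$ of $X_{n-1}$, where $G_n^*$ vanishes. Hence
\begin{equation}\label{small}
\frac1\delta\big|\E\,G_n^*\big(f(\Gamma)\big)\big|\le\frac{2cC}{\delta\lambda}=\frac13.
\end{equation}
On the other hand,
\begin{align*}
\|f(\Gamma)-G_m\|_{L_2}&\le\lambda\delta\|G_n\|_{L_2}+(\lambda+1)\|G_m-\widetilde G\|_{L_2}+\|f(\widetilde G)-\widetilde G\|_{L_2}\\
&\le\lambda\delta C+2c.
\end{align*}
Since $\E\,G_m^*(G_m)=1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{large}
\E\,G_m^*\big(f(\Gamma)\big)\ge1-C(\lambda\delta C+2c)\ge1-\frac15-\frac1{15}=\frac{11}{15}.
\end{equation}
Now \eqref{small}, \eqref{large} and Lemma \ref{key} give $\frac25\le\lambda\ep_m\le\frac15$, a contradiction.
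\end{proof}

The passage from retractions to approximating maps is known (see \cite{HM21,Med}). We include the proof, which also covers sets that do not contain the origin.

\begin{fact}\label{blow}
If a Banach space $E$ admits a Lipschitz retraction $R$ onto a generating compact convex set $K$, then $E$ is Lipschitz approximable.
\end{fact}
\begin{proof}
Let $(z_i)_{i\in\N}$ be dense in $K$, and put $z=\sum_i2^{-i}z_i\in K$. Let $E_0$ consist of the finite sums $\sum_it_iz_i$ with $\sum_it_i=0$. For each $y\in E_0$ we have $z+y/k\in K$ for all large $k$, since the coefficients $2^{-i}+t_i/k$ are then positive and add up to $1$. As $K$ is generating, $\overline{E_0}$ has codimension at most one. Let $P$ be a bounded projection onto it. Let $\rho_k$ be the nearest point map from $\ker P$ onto its ball of radius $k$, which is $1$-Lipschitz. The maps
$$f_k(x)=kR\Big(z+\frac{Px}k\Big)-kz+\rho_k(x-Px)$$
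are equi-Lipschitz and have relatively compact range. Each point of the dense set $E_0+\ker P$ is fixed by $f_k$ for all large $k$. Hence $f_k\to\Id$ pointwise.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{precise}, the space $X$ is not Lipschitz approximable. In view of Fact \ref{blow}, it only remains to choose the exponents so that $W$ can be taken inside $Z$.

By the theorem of Maurey, Pisier and Krivine \cite{MP76,Kri76}, $\ell_s$ is finitely representable in the infinite dimensional space $Z$ when $s$ is the supremum of the types of $Z$, and also when $s$ is the infimum of its cotypes. By hypothesis one of these numbers differs from $2$. Since $\ell_{3/2}$ is finitely representable in $\ell_1$ and in $\ell_\infty$, there is $p\in(1,\infty)\setminus\{2\}$ such that $\ell_p$ is finitely representable in $Z$. We take $p_n=p$ for all $n$.

A subspace of codimension at most $k$ in $\ell_p^{d(k+1)}$ contains $d$ disjointly supported unit vectors. Thus $\ell_p$ is finitely representable in every finite codimensional subspace of $Z$. The space $F_n$ is $3$-isomorphic to an $\ell_p$-sum of Euclidean spaces, which embeds isometrically in $L_p$. So every finite codimensional subspace of $Z$ contains a $4$-isomorphic copy of $F_n$.

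We now use Mazur's argument. Choose inductively subspaces $Z_n\subset Z$ and finite sets $\Lambda_n\subset B_{Z^*}$ such that $Z_n$ is $4$-isomorphic to $F_n$, the functionals in $\Lambda_1\cup\dots\cup\Lambda_{n-1}$ vanish on $Z_n$, and
$$\|z\|\le2\max_{z^*\in\Lambda_n}|z^*(z)|\qquad(z\in Z_1+\dots+Z_n).$$
Let $W=\overline{\spn}\bigcup_nZ_n$. The natural projections of $W$ onto $Z_1+\dots+Z_n$ have norm at most $2$, so those onto $Z_n$ have norm at most $4$. This gives \eqref{ambient}.
\end{proof}

\begin{corollary}\label{cor}
\leavevmode
\begin{enumerate}
\item For $1<p<\infty$, $p\ne2$, some subspace of $\ell_p$ is approximable but not Lipschitz approximable.
\item The space $X$ contains a null sequence which is not contained in any compact Lipschitz retract of $X$, convex or not.
\item There is a separable space of type $2$, and of cotype $q$ for all $q>2$, which is not Lipschitz approximable.
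\end{enumerate}
\end{corollary}
\begin{proof}
(1): Spaces with separable dual are approximable by \cite{Kal12}, so this follows from Theorem \ref{main}.

(2): Choose $t_j>0$ with $t_jM_j\subset\frac1jB_X$, and list the finite sets $t_jM_j$, $j\in\N$, one after another. If a $j$-Lipschitz map $R$ with compact range fixed this sequence, then $x\mapsto R(t_jx)/t_j$ would contradict Theorem \ref{precise}.

(3): Take $\frac1{p_n}=\frac12-\frac1{4\sqrt n}$. Then $\gamma_n=-\sqrt n/36$, so \eqref{adm} holds. Each $F_n$ is $3$-isomorphic to a finite dimensional subspace of $L_{p_n}$, where $2<p_n\le4$ and $p_n\to2$. Hence the spaces $F_n$ have bounded type $2$ constants and, for each $q>2$, bounded cotype $q$ constants. It suffices to let $W$ be their $\ell_2$-sum and apply Theorem \ref{precise}.
\end{proof}

\section{A retraction without the approximation property}\label{secondsec}

We now show that the failure of the approximation property does not by itself rule out a retraction.

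\begin{theorem}\label{second}
There is a separable uniformly convex Banach space $V$ which fails the approximation property and admits a $4$-Lipschitz retraction onto a generating compact convex symmetric subset.
\end{theorem}

The elements of $V$ are vector valued functions on $(0,\infty)$, and the retraction shifts a function to the left until it enters the compact set. The use of shifts on vector valued functions to obtain compact approximations of the identity goes back to Willis \cite{Wil92}. Here the norm is designed so that the stopped shift is a Lipschitz map.

For $k,n\in\N_0$ and $r>0$ we put
$$\omega_{k,n}(r)=\frac{r^{2k+2}}{(2k+2)!}\,e^{nr+r^2},\qquad\theta_{k,n}(r)=\frac{2k+2}r+n+2r\ge4.$$

\begin{fact}\label{weights}
Let $\omega=\omega_{k,n}$ and $\theta=\theta_{k,n}$. The function $\omega$ and all its derivatives are positive and increasing on $(0,\infty)$, and $\omega'(0)=0$. For $r,s>0$ and $j\in\N_0$,
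$$\omega'=\theta\omega,\qquad(\omega')^2\le2\omega\omega'',\qquad\omega_{k,n}\le\omega_{k+1,n}'',\qquad\frac{s^j}{j!}\,\omega^{(j)}(r)\le\omega(r+s).$$
\end{fact}
\begin{proof}
The function $\omega$ is entire with nonnegative Taylor coefficients. This gives the first assertion and the last inequality. The identity $\omega'=\theta\omega$ is immediate. Since $\theta'\ge-(2k+2)/r^2\ge-\theta^2/2$, we have $\omega''=(\theta^2+\theta')\omega\ge\theta^2\omega/2$, that is, $(\omega')^2\le2\omega\omega''$. Finally, $\omega_{k,n}$ is one of the three nonnegative terms in the Leibniz expansion of $\omega_{k+1,n}''$.
\end{proof}

Let $\varphi(r)=e^{-8r^2}$. On the complex disc $|z-r|\le r/2$ we have $|z|\ge r/2$ and $|\arg z|\le\pi/6$, so $\operatorname{Re}z^2\ge r^2/8$. Cauchy's estimate gives $|\varphi^{(k)}(r)|\le k!\,(2/r)^ke^{-r^2}$. Therefore
$$b_n:=\sum_{k\ge0}\int_0^\infty\omega_{k,n}\,|\varphi^{(k)}|^2\,dr\le\sum_{k\ge0}\frac{4^k(k!)^2}{(2k+2)!}\int_0^\infty r^2e^{nr-r^2}\,dr<\infty,$$
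because $4^k(k!)^2/(2k+2)!=O(k^{-3/2})$.

Fix a subspace $Y$ of $\ell_4$ without the approximation property \cite[Theorem 2.d.6]{LT77}. By Grothendieck's criterion \cite[Theorem 1.e.4]{LT77}, a Banach space $Y$ fails this property if and only if there are $y_i\in Y$ and $y_i^*\in Y^*$ with $\sum_i\|y_i^*\|\|y_i\|<\infty$ and
\begin{equation}\label{groth}
\sum_iy_i^*(y)y_i=0\quad(y\in Y),\qquad\sum_iy_i^*(y_i)\ne0.
\end{equation}
After rescaling, we may assume that $\|y_i\|\le1$, $y_i\to0$ and $\sum_i\|y_i^*\|<\infty$. Let $E_0=\{0\}$. For $n\ge1$, choose a finite dimensional subspace $E_n\subset Y$ with $b_n\sup_id(y_i,E_n)^2\le2^{-n}$. We write $|y|_n=d(y,E_n)$.

For $v\in C^\infty((0,\infty);Y)$ and $j=0,1,2$, define
$$N_j(v)=\bigg(\sum_{k,n\ge0}\int_0^\infty\omega_{k,n}^{(j)}(r)\,|v^{(k)}(r)|_n^2\,dr\bigg)^{1/2}\in[0,\infty].$$
Let $V=\{v:N_0(v)<\infty\}$, with the norm $\|v\|=N_0(v)$, and let
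$$K=\{v:N_1(v)\le1\}.$$
Since $2N_0\le N_1$, the set $K$ is a bounded convex symmetric subset of $V$.

\begin{proposition}\label{space}
$V$ is a uniformly convex Banach space without the approximation property, and $K$ is compact.
\end{proposition}
\begin{proof}
For $0<\alpha<\alpha'$ and a smooth function $h$, the supremum of $|h|_n$ on $[\alpha,\alpha']$ is at most its mean value plus $\int_\alpha^{\alpha'}|h'|_n$. Applied to $h=v^{(k)}$, this yields
\begin{equation}\label{point}
\sup_{\alpha\le r\le\alpha'}|v^{(k)}(r)|_n\le C(\alpha,\alpha',k)\,e^{-n\alpha/2}\|v\|\qquad(v\in V,\ n\in\N_0).
\end{equation}
By the case $n=0$, a Cauchy sequence in $V$ converges locally uniformly together with all its derivatives. Fatou's lemma then shows that $V$ is complete.

The space $V$ is isometric to a subspace of an $\ell_2$-sum of spaces of the form $L_2((0,\infty);Y/E_n)$. The quotients $Y/E_n$ are uniformly convex with a common modulus. This property is preserved by passing to $L_2$-spaces and $\ell_2$-sums \cite{Day41}, so $V$ is uniformly convex.

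Put $v_i=\varphi\,y_i$ and $v_i^*(v)=y_i^*(v(1))/\varphi(1)$. Then $\|v_i\|^2=\sum_nb_n|y_i|_n^2\le b_0+1$, and $\sum_i\|v_i^*\|<\infty$ by \eqref{point}. For each $v\in V$, the series $\sum_iv_i^*(v)v_i$ converges in $V$, and its sum vanishes at every $r$ by \eqref{groth}. As $\sum_iv_i^*(v_i)=\sum_iy_i^*(y_i)\ne0$, the space $V$ fails the approximation property.

Finally, let $(w_j)$ be a sequence in $K$. By \eqref{point}, for each $k$ the functions $w_j^{(k)}$ are locally equi-Lipschitz. Their values at a given $r$ form a bounded set, which lies arbitrarily close to the finite dimensional space $E_n$ for large $n$ and is therefore relatively compact. By the Arzel\`a--Ascoli theorem, we may pass to a subsequence converging locally uniformly, with all derivatives, to some $w$. Fatou's lemma gives $w\in K$.

Given $L>0$, the triples $(k,n,r)$ with $\theta_{k,n}(r)>L$ contribute at most $N_1(w_j-w)^2/L\le4/L$ to $\|w_j-w\|^2$. The other triples satisfy $2/L\le r\le L/2$, $n\le L$ and $k\le L^2$, so their contribution tends to $0$. Hence $w_j\to w$ in $V$.
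\end{proof}

For $s\ge0$ let $(U_sv)(r)=v(r+s)$. For $s>0$ and $v\in V$ we put
$$\Phi(s,v)=N_1(U_sv)^2,\qquad\Psi(s,v)=N_2(U_sv).$$

\begin{lemma}\label{shift}
$(U_s)_{s\ge0}$ is a strongly continuous semigroup of contractions on $V$. The functions $\Phi$ and $\Psi$ are finite and continuous on $(0,\infty)\times V$ and nonincreasing in $s$, and $\Phi(s,v)\le\|v\|^2/s$. Moreover, for $0<s\le t$ and $v,w\in V$,
\begin{align}
\Phi(s,v)-\Phi(t,v)&=\int_s^t\Psi(u,v)^2\,du,\label{dissip}\\
\|U_tv-U_sv\|&\le\int_s^t\Psi(u,v)\,du,\label{speed}\\
\Phi(s,v)-\Phi(s,w)&\le2\sqrt2\,\Psi(s,v)\,\|v-w\|.\label{slope}
\end{align}
\end{lemma}
\begin{proof}
A change of variable gives
\begin{equation}\label{change}
N_j(U_sv)^2=\sum_{k,n}\int_s^\infty\omega_{k,n}^{(j)}(r-s)\,|v^{(k)}(r)|_n^2\,dr.
\end{equation}
By Fact \ref{weights}, this quantity is nonincreasing in $s$ and is at most $j!\,s^{-j}\|v\|^2$. In particular $\|U_s\|\le1$. As $s\to0$, all derivatives of $U_sv$ converge pointwise to those of $v$. Apply Fatou's lemma to the nonnegative functions
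$$2|(U_sv)^{(k)}|_n^2+2|v^{(k)}|_n^2-|(U_sv-v)^{(k)}|_n^2.$$
It gives $4\|v\|^2\le4\|v\|^2-\limsup_{s\to0}\|U_sv-v\|^2$, so the semigroup is strongly continuous. For $s_0>0$, each $N_j\circ U_{s_0}$ is a continuous seminorm on $V$. Writing $U_s=U_{s_0}U_{s-s_0}$ for $s>s_0$, we obtain the continuity of $\Phi$ and $\Psi$.

Identity \eqref{dissip} follows from \eqref{change} and Tonelli's theorem, since $\omega_{k,n}'(0)=0$. By Minkowski's integral inequality, $\|U_tv-U_sv\|\le\int_s^tN_0(U_uv')\,du$. Since $\omega_{k,n}\le\omega_{k+1,n}''$, we have $N_0(U_uv')\le N_2(U_uv)$, which proves \eqref{speed}.

Finally, $|y|_n^2-|z|_n^2\le2|y|_n|y-z|_n$ for $y,z\in Y$. Together with $\omega'\le\sqrt{2\omega''\omega}$ and the Cauchy--Schwarz inequality, this gives
$$\Phi(s,v)-\Phi(s,w)\le2\sqrt2\,N_2(U_sv)\,N_0(U_sv-U_sw),$$
and \eqref{slope} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
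By Lemma \ref{shift}, $U_sv$ belongs to a multiple of $K$ for every $s>0$, and $U_sv\to v$ as $s\to0$. So $K$ is generating and $V$ is separable. In view of Proposition \ref{space}, it remains to construct the retraction. Put
$$\tau(v)=\inf\{s>0:\Phi(s,v)\le1\}\le\|v\|^2,\qquad R(v)=U_{\tau(v)}v.$$
If $v\in K$, then $\tau(v)=0$ and $R(v)=v$. If $v\notin K$, then $\tau(v)>0$ because $K$ is closed, and $\Phi(\tau(v),v)=1$ by continuity. Thus $R$ is a retraction onto $K$.

If $\Phi(s,v)>0$, then $U_sv\ne0$ and so $\Psi(s,v)>0$. By \eqref{dissip}, $\Phi(\cdot,v)$ is strictly decreasing as long as it is positive. Hence $\Phi(s,v)<1$ for $s>\tau(v)$, while $\Phi(s,v)>1$ for $0<s<\tau(v)$. For fixed $s$ these strict inequalities are open conditions on $v$. Therefore $\tau$ and $R$ are continuous on $V$.

Let $v,w\notin K$, labelled so that $s=\tau(w)\le t=\tau(v)$. Since $\Phi(t,v)=1=\Phi(s,w)$ and $\Psi(\cdot,v)$ is nonincreasing, \eqref{dissip}--\eqref{slope} give
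\begin{align*}
\Psi(t,v)\,\|U_tv-U_sv\|&\le\int_s^t\Psi(u,v)^2\,du\\
&=\Phi(s,v)-\Phi(s,w)\le2\sqrt2\,\Psi(s,v)\|v-w\|.
\end{align*}
As $U_s$ is a contraction, we conclude that
$$\|R(v)-R(w)\|\le\Big(1+2\sqrt2\,\frac{\Psi(s,v)}{\Psi(t,v)}\Big)\|v-w\|.$$
When $v$ and $w$ tend to a point $v_0\notin K$, both $\Psi(s,v)$ and $\Psi(t,v)$ tend to $\Psi(\tau(v_0),v_0)>0$. Since $1+2\sqrt2<4$, the map $R$ is $4$-Lipschitz on a neighbourhood of each point of $V\setminus K$. By continuity, it is $4$-Lipschitz on every segment whose relative interior misses $K$. As $K$ is convex, any segment in $V$ is the union of at most two such segments and at most one segment contained in $K$, on which $R$ is the identity. Hence $R$ is $4$-Lipschitz.
\end{proof}

\end{document}
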